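\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[Cubic Gauss sums with $\GL(3)$ weights]{A large sieve inequality for cubic Gauss sums with $\GL(3)$ weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large sieve inequality for cubic Gauss sums weighted by the coefficients of a cusp form on $\GL(3)$, and deduce that these two sequences are orthogonal at the primes, with a power saving. As a consequence, Kummer's angles are equidistributed over the primes with a prescribed splitting type in any field of degree at most four.
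\end{abstract}

\maketitle

\section{Introduction}

Large sieve inequalities for characters of a fixed order were given their modern form by D. R. Heath-Brown \cite{HB95}, who settled the quadratic case. He then proved \cite[Theorem 2]{HB00} that, for arbitrary complex numbers $b_n$ and any $\eps>0$,
\begin{equation}\label{HB}
\sumstar_{\N(m)\le M}\Big|\sumstar_{\N(n)\le N} b_n\leg{n}{m}_3\Big|^2\ll_\eps (MN)^\eps\big(M+N+(MN)^{2/3}\big)\sumstar_{\N(n)\le N}|b_n|^2 .
\end{equation}
Here $\omega=\exp(2\pi i/3)$, $\N$ is the norm of the field $F=\Q(\omega)$, and the starred sums are over square-free elements of $\Z[\omega]$ that are \emph{primary}, that is, congruent to $1$ modulo $3$.

P. Gao and L. Zhao \cite{GZ} found a quartic analogue of \eqref{HB}. All orders were treated by V. Blomer, L. Goldmakher and B. Louvel \cite{BGL}, whose bound has been sharpened by A. de Faveri \cite{dF}. The term $(MN)^{2/3}$ in \eqref{HB} cannot be removed. This was shown by A. Dunn and M. Radziwi\l\l\ \cite{DR} under the generalized Riemann hypothesis, and unconditionally in \cite{DDH}.

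The purpose of \eqref{HB} was to study the normalized cubic Gauss sums
\[
g(c)=\frac1{\sqrt{\N(c)}}\sum_{x \bmod c}\chi_c(x)\,\widetilde e\Big(\frac xc\Big),\qquad \chi_c=\leg{\cdot}{c}_3,
\]
at primary primes $c=\varpi$. If $\N(\varpi)=p$ is a rational prime, then Kummer's angle $\theta_p\in[0,\pi]$ is given by
\begin{equation}\label{angle}
\sum_{x\bmod p}e\Big(\frac{x^3}p\Big)=2\sqrt p\,\cos\theta_p=2\sqrt p\;\Re\, g(\varpi).
\end{equation}
Heath-Brown and S. J. Patterson \cite{HBP} proved that the $g(\varpi)$ are equidistributed on the unit circle. Patterson \cite{Pa} showed that, for each fixed unitary Hecke character $\psi$ of $F$,
\begin{equation}\label{Patt}
\sum_{\N(\varpi)\le X}\psi(\varpi)g(\varpi)\log\N(\varpi)=o(X).
\end{equation}
Hence equidistribution persists when the Frobenius of $\varpi$ in an abelian extension is prescribed. These proofs rest on Kubota's metaplectic Eisenstein series.

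Our aim is to replace $\psi$ by an automorphic representation of degree three, for which we know of no substitute for Kubota's theory. Throughout, $\pi$ is a fixed unitary cuspidal automorphic representation of $\GL(d)$ over $F$, with $d=3$ or $d=2$. The Ramanujan conjecture is not assumed. We write $\lambda_\pi$ for the coefficients of $L(s,\pi)$, and $S$ for the set consisting of the prime above $3$ and the primes at which $\pi$ ramifies. For primary $c$ we put $a(c)=\lambda_\pi(c)$ if $c$ is square-free and prime to $S$, and $a(c)=0$ otherwise. For a smooth function $W$ supported in $[1/4,4]$, let
\[
T(u,X;W)=\sum_{c\equiv1 \bmod 3}a(c)g(c)\overline{\chi_c}(u)\,W\Big(\frac{\N(c)}X\Big).
\]
The first result is the following inequality.

\begin{theorem}\label{thm1}
For $U,X\ge1$ and $\eps>0$, we have
\begin{equation}\label{main}
\sum_{\substack{u\in\Z[\omega]\\0<\N(u)\le U}}|T(u,X;W)|^2\ll_{\pi,\eps}\|W\|_{10}^2\,(UX)^\eps\big(U+U^{1/3}X^{14/15}\big)X .
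\end{equation}
\end{theorem}

Thus there is perfect orthogonality for $U\ge X^{7/5}$, whereas \eqref{HB} needs $U\ge X^2$. More importantly, \eqref{main} saves a power of $X$ even when $U=1$, which no inequality for arbitrary coefficients can do. From it we derive our main result.

\begin{theorem}\label{thm2}
If $W$ is smooth and supported in $[1,2]$, then for $X\ge2$ and $\eps>0$,
\begin{equation}\label{smooth}
\sum_{\varpi}\lambda_\pi(\varpi)g(\varpi)\log\N(\varpi)\,W\Big(\frac{\N(\varpi)}X\Big)\ll_{\pi,\eps}\|W\|_{11}X^{29/30+\eps}.
\end{equation}
Moreover,
\begin{equation}\label{sharp}
\sum_{\N(\varpi)\le X}\lambda_\pi(\varpi)g(\varpi)\log\N(\varpi)\ll_\pi X^{1-1/700}.
\end{equation}
\end{theorem}

We record two consequences. The second solves Kummer's problem inside a class of non-abelian Chebotarev sets.

\begin{corollary}\label{cor1}
For every unitary cuspidal automorphic representation $\Pi$ of $\GL(3)$ over $\Q$,
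\[
\sum_{\substack{p\le X\\ p\equiv1\bmod3}}\lambda_\Pi(p)\cos\theta_p\,\log p\ll_\Pi X^{1-1/700}.
\]
\end{corollary}

\begin{corollary}\label{cor2}
Let $L/F$ be a finite Galois extension with group $G$. Suppose that every irreducible representation of $G$ is induced from a one-dimensional representation of a subgroup of index at most $3$. Then the $g(\varpi)$ are equidistributed on the unit circle as $\varpi$ runs over the primary primes with a given Frobenius class.

In particular, let $f\in\Z[x]$ be separable of degree at most $4$. Consider the primes $p\equiv1\bmod3$ modulo which $f$ has a given factorization type. If there are infinitely many of them, then their angles $\theta_p$ are uniformly distributed in $[0,\pi]$.
\end{corollary}

The proofs of Theorems \ref{thm1} and \ref{thm2} use no metaplectic forms. Poisson summation in $u$ produces Gauss sums that cancel those in $T(u,X;W)$. What remains is a second moment of cubic twists of $L(s,\pi)$, which we bound by \eqref{HB}. The saving for small $U$ comes from the fact that $u$ and $ub^3$ define the same character.

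These devices have a history. The cancellation of Gauss sums under Poisson summation is central to \cite{DR}. Enlarging a family by multiplying by powers of primes was used by X. Li \cite{Li}, following \cite[Lemma 9]{HB95}. The idea of combining the two in order to bound a single sum is taken from OpenAI's proof of a zero-free half-plane for Dirichlet $L$-functions \cite{OAI}, where it is applied to the M\"obius function with sextic characters. The point here is that in the cubic case any exponent below $2$ in the second moment suffices, and that \eqref{HB} supplies one in degree three.

The method has clear limits. In degree four, \eqref{HB} gives exactly the exponent $2$, and we obtain nothing for $d\ge4$. In particular, we do not prove Corollary \ref{cor2} for all Galois groups. Nor do we advance the question, left open by \cite{GZ}, of the optimal large sieve for Dirichlet characters of fixed order.

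\subsection{Notations}
We write $e(x)=\exp(2\pi ix)$, $\widetilde e(z)=e(z+\overline z)$ and $\delta=\sqrt{-3}$. We set $\|W\|_J=\max_{0\le j\le J}\sup|W^{(j)}|$. The letter $\varpi$ denotes a primary prime, and an ideal prime to $3$ is identified with its primary generator. The functions $\mu$ and $\Lambda$ are the M\"obius and von Mangoldt functions of $F$. Implied constants may depend on $\pi$ and on $\eps$, a small positive number that need not be the same at each occurrence.

\section{Preliminaries}

\subsection{The cubic symbol and the cubic Gauss sum}
The following facts may be found in \cite{HBP}. For primary $b$ and $c$ we have $\chi_c(-1)=1$ and $\chi_c(b)=\chi_b(c)$. We take $\chi_1$ to be identically $1$, also at $0$. Furthermore $|g(c)|=\mu^2(c)$, $g(\overline c)=\overline{g(c)}$, and
\begin{equation}\label{gauss}
g(bc)=g(b)g(c)\overline{\chi_c}(b),\qquad g(\varpi)^3=-\varpi/|\varpi| .
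\end{equation}
On writing $A(c)=a(c)g(c)$, we therefore have
\begin{equation}\label{twist}
A(bc)=A(b)A(c)\overline{\chi_c}(b)
\end{equation}
for all primary $b$ and $c$. Both sides vanish if $(b,c)\ne1$.

For $0\neq v\in\Z[\omega]$, let $\psi_v$ be the primitive Hecke character such that $\psi_v(c)=\chi_c(v)$ for all primary $c$ prime to $v$. It depends only on $v$ modulo cubes. The part of its conductor above $3$ is bounded. The remaining part is the product of the $\varpi$ whose exponent in $v$ is not a multiple of $3$.

Put $V(x)=\exp(-2\pi x/\sqrt3)$. If $\Phi$ is a function on $\Z[\omega]$ that is periodic modulo $q$, then the Poisson summation formula gives, for $U>0$,
\begin{equation}\label{poisson}
\sum_{u}\Phi(u)V\Big(\frac{\N(u)}U\Big)=\frac U{\N(q)}\sum_{k}V\Big(\frac{U\N(k)}{\N(q)}\Big)\sum_{x\bmod q}\Phi(x)\,\widetilde e\Big(\frac{kx}{\delta q}\Big),
\end{equation}
where $u$ and $k$ run over $\Z[\omega]$.

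\subsection{Automorphic $L$-functions}\label{secL}
We use the following standard results; see \cite{GJ}, \cite{JS} and \cite[Chapter 5]{IK}. Let $\alpha_1(\p),\dots,\alpha_d(\p)$ be the inverse roots of the Euler factor of $L(s,\pi)$ at $\p$. Then
\begin{equation}\label{RS}
|\alpha_j(\p)|\le\N(\p)^{1/2},\qquad \sum_{\N(\n)\le x}|\lambda_\pi(\n)|^2\ll x^{1+\eps}.
\end{equation}
For $\p\notin S$, the numbers $\overline{\alpha_j(\p)}$ are a permutation of the $\alpha_j(\p)^{-1}$. Since $d\le3$, every coefficient of the polynomial $\prod_j(1-\alpha_j(\p)x)$ then has modulus $1$ or $|\lambda_\pi(\p)|$. By Cauchy's bound for roots,
\begin{equation}\label{root}
|\alpha_j(\p)|\le2+|\lambda_\pi(\p)|\qquad(\p\notin S).
\end{equation}

Let $\psi$ be a primitive Hecke character of finite order with conductor $\mathfrak f$. At $\p\notin S$ the inverse roots of $L(s,\pi\otimes\psi)$ are $\alpha_j(\p)\psi(\p)$, and at every $\p$ they have modulus at most $\N(\p)^{1/2}$. The function
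\[
q^{s/2}\gamma(s)L(s,\pi\otimes\psi),\qquad \gamma(s)=\prod_{j\le d}(2\pi)^{-s}\Gamma(s+\mu_j),\quad \Re\mu_j>-\tfrac12,
\]
is entire, is bounded in vertical strips and satisfies the usual functional equation. Here $q\ll\N(\mathfrak f)^3$. The factor $\gamma(s)$ does not depend on $\psi$, because $\psi$ is trivial at the complex place.

\section{Strategy for the proof of Theorem \ref{thm1}}

We insert a smooth weight and consider
\[
\Sigma(U,X)=\sum_{u\in\Z[\omega]}V\Big(\frac{\N(u)}U\Big)|T(u,X;W)|^2 .
\]
Poisson summation will relate $\Sigma(U,X)$ to twists of $L(s,\pi)$ by characters with conductor of norm up to about $X^2/U$. For these we have the following mean value estimate.

\begin{lemma}\label{lem1}
Let $h$ be primary, $K\ge1$, $1/2\le\sigma\le2$ and $t\in\mathbb R$. Then
\[
\sum_{0<\N(k)\le K}|L(\sigma+it,\pi\otimes\psi_{kh^2})|^2\ll(K\N(h))^{5/3+\eps}(1+|t|)^4 .
\]
\end{lemma}

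\begin{proof}
For $\sigma=2$ the sum is $O(K)$. We may apply the Phragm\'en--Lindel\"of principle to the vector with entries $(s+1)^{-2}L(s,\pi\otimes\psi_{kh^2})$. Hence it suffices to treat $s=1/2+it$. Put $H=\N(h)$.

Write $k=k_0k_1k_2^2k_3^3$, where every prime factor of $k_0$ divides $3h$, the elements $k_1,k_2,k_3$ are primary and prime to $h$, and $k_1k_2$ is square-free. By Rankin's trick there are $O((KH)^\eps)$ choices for $k_0$, and we fix one. We also restrict to ranges $K_j\le\N(k_j)<2K_j$ for $j=1,2$, with $K_1K_2^2\le K$. There are then $O((K/K_1K_2^2)^{1/3})$ choices for $k_3$. The character $\psi=\psi_{kh^2}$ does not depend on $k_3$, and for primary $n$ it satisfies
\begin{equation}\label{psi}
\psi(n)=\psi_{k_0h^2}(n)\chi_n(k_1)\overline{\chi_n}(k_2).
\end{equation}
The number $q$ of Section \ref{secL} is $O((HK_1K_2)^3)$.

The approximate functional equation \cite[Theorem 5.3]{IK} gives
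\[
|L(s,\pi\otimes\psi)|\le2\Big|\sum_{\n}\frac{\lambda_{\pi\otimes\psi}(\n)}{\N(\n)^s}\cdot\frac1{2\pi i}\int_{(\nu)}\Big(\frac{\sqrt q}{\N(\n)}\Big)^z\frac{\gamma(s+z)}{\gamma(s)}e^{z^2}\frac{dz}z\Big|
\]
for any $\nu>0$. By Stirling's formula, the quotient of gamma factors is $O_\nu((1+|t|)^{3\nu}e^{3\pi|z|})$. Let
\[
Y=\big((HK_1K_2)^{3/2}(1+|t|)^3\big)^{1+\eps}.
\]
On taking $\nu$ large, we see that the terms with $\N(\n)>Y$ contribute $O(1)$. In the other terms we take $\nu=\eps$.

Factor $\n=\n_0n$, where $n$ is the product of the primes outside $S$ that divide $\n$ exactly once. Define a multiplicative function $\varrho$ by
\[
\varrho(\p^j)=\begin{cases}(j+1)^2\N(\p)^{j/2}&\text{if }\p\in S,\\ 0&\text{if }\p\notin S,\ j=1,\\ (j+1)^2(2+|\lambda_\pi(\p)|)^2\N(\p)^{j/2-1}&\text{if }\p\notin S,\ j\ge2.\end{cases}
\]
By \eqref{RS} and \eqref{root}, we have $|\lambda_{\pi\otimes\psi}(\n_0)|\le\varrho(\n_0)$, and $\sum\varrho(\n_0)\N(\n_0)^{-1/2-\eps}$ converges. Cauchy's inequality now yields
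\[
|L(s,\pi\otimes\psi)|^2\ll1+Y^{2\eps}\sum_{\n_0}\frac{\varrho(\n_0)}{\N(\n_0)^{1/2+\eps}}\int_{-\infty}^\infty\Bigg|\sum_{\substack{\N(n)\le Y/\N(\n_0)\\(n,\n_0)=1}}\frac{a(n)\psi(n)}{\N(n)^{s+\eps+i\tau}}\Bigg|^2e^{-\tau^2/2}d\tau .
\]

We insert \eqref{psi}, fix $k_2$, and sum over $k_1$ by means of \eqref{HB}. Since $\sum|a(n)|^2\N(n)^{-1-2\eps}\ll1$, the result is
\[
\ll Y^{\eps}\big(K_1+Y+(K_1Y)^{2/3}\big)\ll(HK_1K_2)^{5/3+\eps}(1+|t|)^4 .
\]
It remains to sum trivially over $k_2$ and $k_3$. As
\[
\Big(\frac K{K_1K_2^2}\Big)^{1/3}K_2\,(K_1K_2)^{5/3}=K^{1/3}K_1^{4/3}K_2^2\le K^{5/3},
\]
the lemma follows.
\end{proof}

The key estimate is the next one, which is proved in Section \ref{sec4}.

\begin{lemma}\label{lem2}
For $U\ge1$ and $X\ge1/4$, we have
\[
\Sigma(U,X)\ll\|W\|_{10}^2(UX)^\eps\,U\Big(X+\Big(\frac{X^2}U\Big)^{5/3}\Big).
\]
\end{lemma}

The first term dominates for $U\ge X^{7/5}$. Essentially the same sum $T(1,X;W)$ occurs about $U^{1/3}$ times in $\Sigma(U,X)$, once for each cube. We therefore expect $|T(1,X;W)|^2$ to be at most about $U^{2/3}X$, and this is non-trivial because $7/5<3/2$. We make this precise in Section \ref{sec5}.

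\section{Proof of Lemma \ref{lem2}}\label{sec4}

We begin with the form of the Poisson summation formula in which the Gauss sums disappear.

\begin{lemma}\label{lem3}
Let $n_1,n_2$ be coprime, square-free and primary, and let $U>0$. Then
\[
g(n_1)\overline{g(n_2)}\sum_u\overline{\chi_{n_1}}\chi_{n_2}(u)V\Big(\frac{\N(u)}U\Big)=\frac U{\sqrt{\N(n_1n_2)}}\sum_k\chi_{n_1}\overline{\chi_{n_2}}(\delta^2k)V\Big(\frac{U\N(k)}{\N(n_1n_2)}\Big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{poisson} to $\Phi=\overline{\chi_{n_1}}\chi_{n_2}$, which is a primitive character modulo $q=n_1n_2$. After the substitution $x\to\delta x$, the sum over $x$ becomes
\[
\Phi(\delta)\overline\Phi(k)\sum_{x\bmod q}\Phi(x)\,\widetilde e(x/q).
\]
By the Chinese remainder theorem, the last sum equals
\[
\overline{\chi_{n_1}}(n_2)\chi_{n_2}(n_1)\,\overline{g(n_1)}g(n_2)\sqrt{\N(q)}.
\]
The first two factors cancel by cubic reciprocity. Finally, $\Phi(\delta)=\overline\Phi(\delta^2)$ and $|g(n_j)|=1$.
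\end{proof}

We shall also need the series
\[
Z(s_1,s_2;v)=\sum_{(n_1,n_2)=1}\frac{a(n_1)\chi_{n_1}(v)\,\overline{a(n_2)\chi_{n_2}(v)}}{\N(n_1)^{s_1}\N(n_2)^{s_2}},\qquad v\ne0,
\]
which converges absolutely for $\Re s_1,\Re s_2>1$.

\begin{lemma}\label{lem4}
The function $Z(s_1,s_2;v)$ is holomorphic for $\Re s_1,\Re s_2>1/2$. If $\eta>0$ and $\Re s_1,\Re s_2\ge1/2+\eta$, then
\[
Z(s_1,s_2;v)\ll_\eta\N(v)^\eps\,|L(s_1,\pi\otimes\psi_v)L(\overline{s_2},\pi\otimes\psi_v)|.
\]
\end{lemma}

\begin{proof}
Consider the Euler product for the quotient of $Z(s_1,s_2;v)$ by
\[
L(s_1,\pi\otimes\psi_v)\overline{L(\overline{s_2},\pi\otimes\psi_v)}.
\]
Each of its factors is a polynomial in $x_1=\N(\p)^{-s_1}$ and $x_2=\N(\p)^{-s_2}$. If $\p\in S$ or $\p\mid v$, then the factor of $Z$ is $1$, so that of the quotient has modulus at most $2^6$. These primes contribute $O(\N(v)^\eps)$.

At any other prime put $y=\lambda_\pi(\p)\psi_v(\p)$. The factor of the quotient is
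\[
(1+yx_1+\overline yx_2)\prod_{j\le d}\big(1-\alpha_j(\p)\psi_v(\p)x_1\big)\big(1-\overline{\alpha_j(\p)\psi_v(\p)}x_2\big).
\]
The linear terms cancel. By \eqref{RS} and \eqref{root}, the factor is therefore
\[
1+O\big((1+|\lambda_\pi(\p)|^2)\N(\p)^{-1-2\eta}\big).
\]
The product of these factors converges absolutely and is $O_\eta(1)$, again by \eqref{RS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
We may suppose that $\|W\|_{10}=1$. Expand the square in $\Sigma(U,X)$ as a sum over $c_1,c_2$, and write $c_j=fn_j$ with $f=(c_1,c_2)$. We apply \eqref{twist} to $A(fn_j)$, and use
\[
|\chi_f(u)|^2=\sum_{\ell\mid f,\ \ell\mid u}\mu(\ell),
\]
where $\ell$ is primary. We then replace $u$ by $\ell u$. These steps introduce the factor $\overline{\chi_{n_1}}\chi_{n_2}(\ell f)=\chi_{n_1}\overline{\chi_{n_2}}(\ell^2f^2)$. Lemma \ref{lem3}, with $U/\N(\ell)$ in place of $U$, now gives
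\begin{equation}\label{dual}
\Sigma(U,X)=U\sum_f|a(f)|^2\sum_{\ell\mid f}\frac{\mu(\ell)}{\N(\ell)}\sum_kI(f,\ell,k).
\end{equation}
Here, with $v=\delta^2k\ell^2f^2$,
\begin{multline*}
I(f,\ell,k)=\sum_{(n_1,n_2)=1}\frac{a(n_1)\chi_{n_1}(v)\overline{a(n_2)\chi_{n_2}(v)}}{\sqrt{\N(n_1n_2)}}\\ \times W\Big(\frac{\N(fn_1)}X\Big)\overline W\Big(\frac{\N(fn_2)}X\Big)V\Big(\frac{U\N(k)}{\N(\ell n_1n_2)}\Big).
\end{multline*}

If $k=0$, then only $n_1=n_2=1$ survives. Hence these terms contribute to \eqref{dual} at most
\begin{equation}\label{zero}
U\sum_{\N(f)\le4X}|a(f)|^2\ll UX^{1+\eps}.
\end{equation}

Suppose now that $k\neq0$, and write $f=\ell h$. Fix a small $\eta>0$ and put $\kappa=5/3+3\eta$. Let $W_1$ and $W_2$ be the Mellin transforms of $W$ and $\overline W$. They are entire, and are $O((1+|s|)^{-10})$ in any fixed vertical strip. Mellin inversion for the three weights gives
\begin{multline*}
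I(f,\ell,k)=\frac1{(2\pi i)^3}\int_{(\kappa)}\int_{(1)}\int_{(1)}\Gamma(w)W_1(w+z_1)W_2(w+z_2)\\ \times\Big(\frac X{\N(f)}\Big)^{z_1+z_2}\Big(\frac{\sqrt3\,X^2}{2\pi U\N(k\ell h^2)}\Big)^wZ(\tfrac12+z_1,\tfrac12+z_2;v)\,dz_1\,dz_2\,dw .
\end{multline*}
By Lemmas \ref{lem1} and \ref{lem4}, we may move $z_1$ and $z_2$ to the line $\Re z=\eta$.

Put $m=\delta^2k\ell$. Then $v=mh^2\ell^3$, so that $\psi_v=\psi_{mh^2}$ and $\N(v)\le\N(mh)^4$. Since $\Gamma(w)$ decays exponentially,
\[
\int_{(\kappa)}|\Gamma(w)W_1(w+z_1)W_2(w+z_2)|\,|dw|\ll(1+|z_1|)^{-10}(1+|z_2|)^{-10}.
\]
Using Lemma \ref{lem4} and the inequality $2|xy|\le|x|^2+|y|^2$, we obtain
\[
I(f,\ell,k)\ll_\eta X^{2\eta}\Big(\frac{X^2}{U\N(mh^2)}\Big)^\kappa\N(mh)^{\eta/2}\int_{-\infty}^\infty\frac{|L(\frac12+\eta+it,\pi\otimes\psi_{mh^2})|^2}{(1+|t|)^{10}}\,dt .
\]

We have $|a(f)|\le|a(\ell)a(h)|$, and \eqref{RS} shows that
\[
\sum_{\ell\mid m}\frac{|a(\ell)|^2}{\N(\ell)}\le\prod_{\varpi\mid m}10\ll_\eta\N(m)^{\eta/2}.
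\]
Thus the terms with $k\ne0$ contribute to \eqref{dual}
\[
\ll_\eta UX^{2\eta}\Big(\frac{X^2}U\Big)^\kappa\sum_h\frac{|a(h)|^2}{\N(h)^{2\kappa-\eta}}\int_{-\infty}^\infty\sum_{m\ne0}\frac{|L(\frac12+\eta+it,\pi\otimes\psi_{mh^2})|^2}{\N(m)^{5/3+2\eta}(1+|t|)^{10}}\,dt .
\]
By Lemma \ref{lem1}, applied to dyadic ranges of $m$, the integral is $O_\eta(\N(h)^{5/3+\eta})$. The sum over $h$ is then dominated by $\sum|a(h)|^2\N(h)^{-5/3}$, which converges. As $\eta$ is arbitrary, the lemma follows from this and \eqref{zero}.
\end{proof}

\section{Amplification by cubes and the proof of Theorem \ref{thm1}}\label{sec5}

Again we suppose that $\|W\|_{10}=1$, and we drop $W$ from the notation. Put $U_0=X^{7/5}$. The left-hand side of \eqref{main} is $O(\Sigma(U,X))$, so Lemma \ref{lem2} proves the theorem when $U\ge U_0$.

Let $U<U_0$ and set $B=C(U_0/U)^{1/3}$, where $C$ is a constant depending on $\pi$. Let $\mathcal P$ be the set of $\varpi\notin S$ with $B<\N(\varpi)\le2B$. If $C$ is large enough, then $|\mathcal P|\gg B/\log B$. For $\varpi\in\mathcal P$ we split $T(u,X)$ according to whether $\varpi$ divides $c$. By \eqref{twist},
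\begin{equation}\label{split}
T(u,X)=T(u\varpi^3,X)+A(\varpi)\overline{\chi_\varpi}(u)\,T\Big(u\varpi,\frac X{\N(\varpi)}\Big).
\end{equation}

We take the square of the modulus and sum over $\varpi\in\mathcal P$ and $0<\N(u)\le U$. Both $u\varpi^3$ and $u\varpi$ have norm at most $8C^3U_0$. A given element has $O(\log2X)$ representations in the form $u\varpi^3$. Hence
\[
|\mathcal P|\sum_{0<\N(u)\le U}|T(u,X)|^2\ll\Sigma(U_0,X)\log2X+\sum_{\varpi\in\mathcal P}|\lambda_\pi(\varpi)|^2\,\Sigma\Big(U_0,\frac X{\N(\varpi)}\Big).
\]
For $X'\le X$ we have $(X'^2/U_0)^{5/3}\le X'$. Thus Lemma \ref{lem2} gives $\Sigma(U_0,X')\ll X^\eps U_0X'$, the sum being zero if $X'<1/4$. By \eqref{RS}, the right-hand side above is therefore $O(U_0X^{1+\eps})$. It follows that
\[
\sum_{0<\N(u)\le U}|T(u,X)|^2\ll\frac{U_0X^{1+\eps}}B\ll U^{1/3}X^{29/15+\eps},
\]
and Theorem \ref{thm1} is proved. \hfill$\Box$

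\section{Gauss sums at the primes}

We turn to Theorem \ref{thm2} and suppose that $\|W\|_{11}=1$. The function $A$ is supported on square-free elements. Hence the left-hand side of \eqref{smooth} equals
\[
\sum_c\Lambda(c)A(c)W(\N(c)/X)+O(1).
\]
Let $R=X^{1/15}$. For $\N(c)>R$, Vaughan's identity reads
\[
\Lambda=\mu_{\le R}*\log\N-(\mu_{\le R}*\Lambda_{\le R})*1+\Lambda_{>R}*(\mu_{>R}*1),
\]
where the subscripts restrict the norm of the argument. We insert this, apply \eqref{twist}, and divide into dyadic ranges. This leaves $O(X^\eps)$ sums of the two kinds considered below, with coefficients $\xi_b,\zeta_n\ll X^\eps$.

\subsection{The linear sums}
These have the form
\[
S_1=\sum_{B\le\N(b)<2B}\xi_bA(b)\sum_nA(n)\overline{\chi_n}(b)(\log\N(n))^jW\Big(\frac{\N(bn)}X\Big),
\]
with $1\le B\le R^2$ and $j\in\{0,1\}$. For $1\le y\le2$ put
\[
W_y(x)=W(xy)\,(\log(xX/B))^j .
\]
The inner sum is $T(b,X/B;W_y)$ with $y=\N(b)/B$. Its modulus is therefore at most
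\[
|T(b,X/B;W_y|_{y=1})|+\int_1^2|T(b,X/B;\partial_yW_y)|\,dy .
\]
Both $W_y$ and $\partial_yW_y$ are supported in $[1/2,2]$ and have norm $\|\cdot\|_{10}\ll\log X$. Cauchy's inequality, \eqref{RS} and Theorem \ref{thm1} give
\[
S_1\ll X^\eps B^{1/2}\big(X+B^{1/3}(X/B)^{29/15}\big)^{1/2}\ll X^\eps\big(X^{17/30}+B^{-3/10}X^{29/30}\big).
\]

\subsection{The bilinear sums}
These have the form
\[
S_2=\sum_{B\le\N(b)<2B}\ \sum_{N\le\N(n)<2N}\xi_bA(b)\,\zeta_nA(n)\,\overline{\chi_n}(b)W\Big(\frac{\N(bn)}X\Big),
\]
with $BN\asymp X$ and $B,N\gg R$. We separate the variables in $W$ by Mellin inversion. Then Cauchy's inequality, \eqref{HB} and \eqref{RS} give
\[
S_2\ll X^{1/2+\eps}\big(B+N+X^{2/3}\big)^{1/2}\ll X^{29/30+\eps}.
\]
The bounds for $S_1$ and $S_2$ together establish \eqref{smooth}.

\section{Completion of the proofs}

\begin{proof}[Proof of \eqref{sharp}]
It suffices to treat the range $X<\N(\varpi)\le2X$ for large $X$. Let $\Delta=X^{-1/345}$. Choose $0\le W\le1$ supported in $[1,2]$ and equal to $1$ on $[1+\Delta,2-\Delta]$, with $\|W\|_{11}\ll\Delta^{-11}$. The range contains $O(\Delta X)$ elements of $\Z[\omega]$ at which the weight differs from $1$. By Cauchy's inequality and \eqref{RS}, inserting the weight costs $O(\Delta^{1/2}X^{1+\eps})$. In view of \eqref{smooth}, the sum is
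\[
\ll X^\eps\big(\Delta^{-11}X^{29/30}+\Delta^{1/2}X\big)\ll X^{1-1/690+\eps}.
\]
This finishes the proof of Theorem \ref{thm2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\pi$ be the base change of $\Pi$ to $F$. It is cuspidal because $[F:\Q]=2$ does not divide $3$; see \cite{AC}. If $p=\varpi\overline\varpi$ is unramified for $\Pi$, then $\lambda_\pi(\varpi)=\lambda_\pi(\overline\varpi)=\lambda_\Pi(p)$, and $g(\varpi)+g(\overline\varpi)=2\cos\theta_p$ by \eqref{angle}. There are $O(X^{1/2})$ inert primes of norm at most $X$, and by \eqref{RS} they contribute $O(X^{3/4+\eps})$ to \eqref{sharp}. The corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use Weyl's criterion, the orthogonality of characters, Chebotarev's theorem and partial summation. It is then enough to show that
\begin{equation}\label{weyl}
\sum_{\N(\varpi)\le X}\operatorname{tr}\rho(\mathrm{Frob}_\varpi)\,g(\varpi)^m\log\N(\varpi)=o(X)
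\end{equation}
for each irreducible representation $\rho$ of $G$ and each integer $m\ne0$, the ramified primes being omitted. By complex conjugation we may assume that $m=3j$ or $m=3j+1$.

Let $\phi$ be the Hecke character given by $\phi(c)=c/|c|$ for primary $c$. By \eqref{gauss} we have $g(\varpi)^{3j}=(-1)^j\phi(\varpi)^j$. By hypothesis, $\rho$ is induced from a Hecke character $\vartheta$ of finite order of an extension $E/F$ of degree $\dim\rho\le3$.

Suppose that $m=3j$. Then $L(s,\rho\otimes\phi^j)$ is the $L$-function of the Hecke character $\vartheta\cdot(\phi^j\circ N_{E/F})$. As $j\ne0$, this character is not a power of the norm, and \eqref{weyl} is Hecke's prime number theorem.

Suppose that $m=3j+1$. If $\dim\rho=1$, then \eqref{weyl} is Patterson's estimate \eqref{Patt}. If $\dim\rho$ is $2$ or $3$, then the irreducible monomial representation $\rho$ corresponds to a cuspidal representation $\pi_\rho$, by \cite{JL} and \cite{JPSS} respectively. In this case \eqref{weyl} follows from \eqref{sharp} with $\pi=\pi_\rho\otimes\phi^j$.

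For the last assertion, let $L$ be the splitting field of $f$ over $F$. Its group is a subgroup of $S_4$, and all irreducible representations of such a group are monomial of dimension at most $3$. Apart from finitely many $p=\N(\varpi)$, the factorization type of $f$ modulo $p$ is the cycle type of $\mathrm{Frob}_\varpi$. The inert primes have density zero. The assertion therefore follows from the first part and \eqref{angle}.
\end{proof}

\end{document}
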